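# KAM Tori for 1D Nonlinear Wave Equations with Arbitrary Potential and Arbitrary Nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $u_{tt}-u_{xx}+V(x)u=f(u)$ on the circle. The potential $V$ is any smooth function with $-\partial_x^2+V>0$, and $f=O(u^2)$ is any non-zero analytic function. We prove that for every $d\ge2$ there are Cantor families of small, linearly stable, quasi-periodic solutions with $d$ frequencies. No potential is excluded and no twist condition is imposed on $f$. Genericity is required only of the excited modes, which range over a set of density one, and of the amplitudes.

## 1. Introduction and Results

KAM theory for the wave equation
$$u_{tt}+Au=f(u),\qquad A=-\partial_x^2+V(x),\qquad f(u)=O(u^2),\tag{1.1}$$
began with Kuksin [K] and Wayne [W], who imposed Dirichlet conditions and used $V$ as a parameter. Under periodic conditions the eigenvalues of $A$ come in asymptotically equal pairs. Craig and Wayne [CW] and Bourgain [B] dealt with this by Lyapunov–Schmidt methods. Chierchia and You [CY] then allowed matrix blocks in the KAM normal form. They obtained linearly stable tori for any analytic $f$ and for *most* potentials in a $d$-parameter family. Their theorem says nothing about a given potential.

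For a given equation the amplitudes must serve as parameters, as in Pöschel [P2]. The results known to us then restrict $V$, or $f$, or both.

- Constant potentials with cubic $f$ are treated on the circle in [BKS] and [Bt].
- Liang and You [LY] allow any odd $f$, for almost every constant potential and Dirichlet conditions.
- Wang [Wg] treats $V=1$ and power nonlinearities in any dimension, under algebraic conditions on the modes and without stability.
- Berti and Bolle [BBo] treat cubic $f$ and generic $V$. Dong, Jian and Yuan [DJY] treat cubic $f$ and almost every white-noise potential, with Dirichlet conditions.
- The closest work is Yuan's [Y]. He treats a prescribed smooth potential of non-zero mean, with cubic $f$ and Dirichlet conditions. The idea of exciting high, separated modes comes from there.

Here we remove both restrictions in the periodic problem. **For every smooth $V$ with $A>0$, every analytic $f\not\equiv0$ and every $d\ge2$, equation (1.1) has linearly stable $d$-dimensional KAM tori arbitrarily close to zero.** They are close to sums of $d$ travelling waves, whose wave numbers can be taken in a set of density one. The precise statement is Theorem 2. It covers, for example, $f=u^2$, $u^4$ or $1+u-e^u$, with $V=1$ or $V=2+\cos x$.

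Three difficulties arise.

1. The spectral gaps of $A$ may be open or closed in any pattern. We take the amplitude polynomially small in the wave numbers, so that it is still much larger than the gaps at the excited modes.
2. When $f$ begins with an even power, the twist appears at second order and may cancel against odd terms. We show that it has poles, as a function of the complexified ratios of the wave numbers. These poles prevent any identical cancellation.
3. The linear frequencies may satisfy exact relations of high order which the amplitudes fail to break. Such a relation forces an explicit function of the wave numbers to take integer values, and we show that this is rare.

The paper is organized as follows. Section 2 states a KAM theorem, and Section 3 applies it to (1.1). The KAM theorem is proved in Sections 4 and 5. Section 6 contains the measure estimates, which are the main new part. Three lemmata are proved in the Appendix.

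## 2. An infinite dimensional KAM Theorem

The theorem of this section is a variant of those in [P1] and [CY]. We need a threshold that is polynomial in the Diophantine constant. As in [BBi], the non-resonance conditions are imposed only on the final frequencies.

### 2.1 Spaces

Let $\zeta=(\zeta_a)_{a\ge0}$ with $\zeta_a\in\mathbb C^{d_a}$ and $d_a\le2$. For $\sigma\ge1$ put $\|\zeta\|_\sigma=\sum\langle a\rangle^\sigma|\zeta_a|$, where $\langle a\rangle=\max(1,|a|)$. The norm of a linear or multilinear map between such $\ell^1$ spaces is equivalent to the supremum of its weighted column sums. Hence *applying uniformly bounded linear maps to its blocks changes the norm by at most a bounded factor*.

Let $\mathcal O=[1,2]^d$ and
$$D(r,s)=\{|\mathrm{Im}\,\theta|<r,\ |y|<s^2,\ \|\zeta\|_\sigma+\|\bar\zeta\|_\sigma<s\}.$$
The equations of motion are $\dot\theta=H_y$, $\dot y=-H_\theta$, $\dot\zeta=-\mathrm iH_{\bar\zeta}$. When counting degrees, $y$ has degree two.

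### 2.2 Functions

Fix $L\ge1$. For $F$ real analytic on $D(r,s)$ and $C^L$ in $\xi\in\mathcal O$, put
$$|F|_{r,s}=\sup\max_{|\alpha|\le L}\Big(|\partial_\xi^\alpha F_y|+s^{-2}|\partial_\xi^\alpha F_\theta|+s^{-1}\|\partial_\xi^\alpha\nabla_{\zeta,\bar\zeta}F\|_{\sigma+1}\Big).$$
Cauchy's inequality and Leibniz' rule give, for $0<\delta,\eta<1$,
$$|\{F,G\}|_{r-\delta,(1-\delta)s}\le C\delta^{-1}|F|_{r,s}|G|_{r,s},\qquad |F|_{r,\eta s}\le\eta^{-2}|F|_{r,s}.\tag{2.1}$$

### 2.3 Normal forms and the KAM result

A *normal form* is a Hamiltonian
$$\mathcal N=\omega(\xi)\cdot y+\sum_a\langle\Omega_a(\xi)\zeta_a,\zeta_a\rangle,\qquad\Omega_a\text{ Hermitian},\quad\Omega_a=O(\langle a\rangle).$$
Write $\zeta^\iota=\zeta,\bar\zeta,1$ for $\iota=1,-1,0$. On the coefficients of $e^{-\mathrm ik\cdot\theta}\zeta_a^\iota\zeta_b^{\iota'}$, the operator $\{\mathcal N,\cdot\}$ acts as $\mathrm i\mathcal L$, where, up to transposing factors,
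$$\mathcal L=k\cdot\omega+\iota\,\Omega_a\otimes1+\iota'\,1\otimes\Omega_b .\tag{2.2}$$
This is a Hermitian matrix of size at most four. We call $\mathcal L$ *proper* unless $k=0$ and either $\iota=\iota'=0$, or $a=b$ and $\iota=-\iota'$.

**Theorem 1.** *Given $d,L,\tau$, there are $c_0,C_0,C>0$ with the following property. Suppose that the $\xi$-derivatives of $\omega$ and $\Omega_a$ of orders $1,\dots,L$ are bounded by $1$. Suppose also that $0<\gamma\le1$ and $|\mathcal P|_{1,1}\le\mu\le c_0\gamma^{C_0}$. Then there is a normal form $\mathcal N_*$, defined on all of $\mathcal O$, with*
$$|\omega_*-\omega|_{C^L}+\sup_a\langle a\rangle\|\Omega_{*a}-\Omega_a\|_{C^L}\le C\mu .$$
*Let $\mathcal O_*$ be the set where all proper operators of $\mathcal N_*$ satisfy $\|\mathcal L^{-1}\|\le\langle k\rangle^\tau/\gamma$. For $\xi\in\mathcal O_*$ there is a real analytic symplectic map $\Phi$ on $D(\frac12,\frac12)$, $\mu^{1/2}$-close to the identity, such that*
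$$(\mathcal N+\mathcal P)\circ\Phi=\mathrm{const}+\mathcal N_*+\text{terms of degree}\ge3 .$$

The torus $\Phi(\mathbb T^d\times\{0\})$ is then invariant. Its normal variational equation is $\dot\zeta_a=-\mathrm i\Omega_{*a}\zeta_a$, which preserves $\|\zeta\|_\sigma$. This is what we mean by *linear stability*.

## 3. Application to 1D wave equations

### 3.1 The main theorem

We normalize the measure on $\mathbb T=\mathbb R/2\pi\mathbb Z$ and assume $A>0$. Then
$$m:=\int V=\langle A1,1\rangle>0 .$$
Let $E_0$ be the ground state space, and let $E_a$, $a\ge1$, be the spectral subspace of the $a$-th pair of eigenvalues. We call $E_a$ a *cluster*.

We use the classical asymptotics for smooth $V$ (see [M, Ch. 1]). Both eigenvalues of $A^{1/2}$ on $E_a$ have the same complete expansion
$$a+\vartheta(a),\qquad\vartheta(a)\sim\frac m{2a}+\frac c{a^3}+\cdots\quad\text{(odd powers)}.\tag{3.1}$$
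Moreover $E_a$ has an orthonormal basis $\varphi_a$, $\varphi_{-a}=\bar\varphi_a$, with
$$\varphi_a=e^{\mathrm iax}p_a,\qquad p_a\sim1+\sum_{l\ge1}p^{(l)}(x)a^{-l}\ \text{ in }C^\infty(\mathbb T),\qquad|p_a|^2=1+O(a^{-2}).\tag{3.2}$$
The $\varphi_{\pm a}$ are the WKB solutions, corrected by $O(a^{-\infty})$.

For $n=(n_1,\dots,n_d)\in\mathbb Z_+^d$ put $N=\max n_i$ and $\nu=n/N$. Densities are taken with respect to the cubes $[1,R]^d$.

**Theorem 2.** *Let $V\in C^\infty(\mathbb T,\mathbb R)$ with $A>0$. Let $f\not\equiv0$ be real analytic near $0$ with $f(0)=f'(0)=0$, and let $d\ge2$. There is a set $\mathcal S\subset\mathbb Z_+^d$ of density one with the following property.*

*For each integer $\sigma\ge1$ there is $M_0$, and for each $M\ge M_0$ there is $N_0$, such that the following holds whenever*
$$n\in\mathcal S,\qquad N\ge N_0,\qquad N^{-M}\le\varepsilon\le N^{-M_0}.$$
*There is a closed set $\mathcal O_*\subset[1,2]^d$ of measure at least $1-\varepsilon$ such that, for $\xi\in\mathcal O_*$, equation (1.1) has a smooth solution $u=U(\omega t,x)$. The vector $\omega$ is Diophantine, $U$ is analytic in $\theta$, and*
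$$\sup_\theta\Big\|U(\theta,\cdot)-2\varepsilon\sum_{i=1}^d\sqrt{\xi_i}\,\mathrm{Re}\big(e^{-\mathrm i\theta_i}\varphi_{n_i}\big)\Big\|_{C^\sigma}\le\varepsilon^{3/2}.$$
*The corresponding invariant torus is linearly stable.*

**Remarks.** (i) Since $\sigma$ and $M$ are arbitrary, such tori exist in every $C^\infty$ neighborhood of zero. All eigenvalues above the ground state may be double.

(ii) Unlike [CY], we do not prescribe the modes. Nor do we let $\varepsilon\to0$ with $n$ fixed.

(iii) Positivity cannot simply be dropped. If $A\phi=0$ with $\phi>0$ and $f=u^2$, then $\partial_t^2\int u\phi=\int u^2\phi$. In that case there is no non-zero quasi-periodic solution.

### 3.2 Coordinates and typical modes

*Negligible* means $O(N^{-\infty})$. Exponents $C$ in bounds $N^C$ never depend on $n$, $\varepsilon$ or $M$.

Let $A'$ be obtained from $A$ by replacing the two eigenvalues of each cluster $a\ge\sqrt N$ by their mean. By (3.1), $A-A'$ is negligible and smoothing. Put $\phi_j=\varphi_j$ for $|j|\ge\sqrt N$. For $a<\sqrt N$, let $\phi_{\pm a}$ be orthonormal eigenfunctions spanning $E_a$. Thus $A'\phi_j=\lambda_j^2\phi_j$ with $\lambda_j>0$.

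Write $-f=\sum_{l\ge2}g_l$ with $g_l(u)=c_lu^l$. Let $G_{l+1}$ be the primitive of $g_l$ vanishing at $0$, and $G=\sum G_l$. Then (1.1) has the Hamiltonian
$$H=\sum_{j\in\mathbb Z}\lambda_j|z_j|^2+\int G(u)+\tfrac12\langle(A-A')u,u\rangle,\qquad u=\sum_j\frac{z_j\phi_j+\bar z_j\bar\phi_j}{\sqrt{2\lambda_j}}.\tag{3.3}$$
By (3.2), $\|z\|_\sigma$ is equivalent to a weighted Wiener norm of $\sum z_j\phi_j$, uniformly in $N$. So the vector field of $\int G(u)$ is analytic near zero, from $\|\cdot\|_\sigma$ to $\|\cdot\|_{\sigma+1}$.

The variables $z_{n_i}$ are tangential, and $I_i=|z_{n_i}|^2$. The other variables with $|j|=a$ form the normal block $\zeta_a$. In particular $\zeta_{n_i}=z_{-n_i}$. A monomial with at most two normal factors has a *divisor*
$$\sum_ik_i\lambda_{n_i}+\iota\lambda_j+\iota'\lambda_{j'} .\tag{3.4}$$
We call it *trivial* if it vanishes identically when each $\lambda_j$ is replaced by an indeterminate depending only on $|j|$.

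We shall impose countably many *requirements* on $n$, depending only on $V,f,d$. Each has a tolerance which can be chosen so that it fails on a set of arbitrarily small upper density. Two kinds occur repeatedly:

- $|\Phi(\nu)|\ge\delta$, for a non-zero homogeneous rational function $\Phi$;
- $\mathrm{dist}(\rho n_i,\mathbb Z)\ge\delta$, for an irrational $\rho$.

Given $\eta>0$, let the $l$-th requirement fail on a set of upper density less than $2^{-l}\eta$. After deleting finitely many points, this set fills less than that proportion of every cube $[1,R]^d$. Hence there is a set $\mathcal G$ of lower density at least $1-\eta$ on which each requirement holds with finitely many exceptions.

A *typical sequence* is a sequence in such a $\mathcal G$ along which $N\to\infty$ and $\nu$ converges. Its limit is *generic*: it is a zero of none of the countably many functions $\Phi$ that we shall meet. In particular $n_i\asymp N$. *A property which cannot fail along a whole typical sequence holds on a set of density one.*

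**Lemma 3.1.** *Fix $k$. Along a typical sequence, all non-trivial divisors (3.4) eventually have modulus at least $N^{-4}$.*

The proof is in the Appendix.

### 3.3 Birkhoff normal form

**Proposition 3.1.** *Fix $K$. Suppose that $n_i\ge N^{2/3}$, that $|n_i-n_j|\ge N^{2/3}$ for $i\ne j$, and that the bound of Lemma 3.1 holds for $|k|\le K$. On the ball $\|z\|_\sigma<N^{-C}$ there is a symplectic map $\Psi$ with $\|\Psi z-z\|_{\sigma+1}\le N^C\|z\|_\sigma^2$ and*
$$H\circ\Psi=\sum\lambda_j|z_j|^2+Z(I)+\sum_a\langle B_a(I)\zeta_a,\zeta_a\rangle+Q+R .$$
*Here $Z$ and $\langle a\rangle B_a$ are polynomials with coefficients $O(N^C)$, and $B_a$ is Hermitian. The polynomial $Q$ is at least cubic in $\zeta$, and its vector field is $O(N^C)$ in $\|\cdot\|_{\sigma+1}$. Finally, $\|X_R\|_{\sigma+1}\le N^C\|z\|_\sigma^K+O(N^{-\infty})$.*

*Proof.* We use momentum weights, as in [BBP]. Give $z_j$ momentum $j$ and $\bar z_j$ momentum $-j$, and let $\pi$ be the total momentum of a monomial. For a homogeneous polynomial, multiply each coefficient by $\langle\pi/\sqrt N\rangle^l$. Let $|\cdot|_l$ be the norm of the resulting vector field, as a multilinear map from $\|\cdot\|_\sigma$ to $\|\cdot\|_{\sigma+1}$.

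Momenta add under brackets. By Section 2.1, therefore, $|\{Q_1,Q_2\}|_l\le C_l|Q_1|_l|Q_2|_l$, and division by non-trivial divisors costs at most $N^4$.

The $l$-th derivative of $e^{-\mathrm ijx}\phi_j$ is $O(N^{l/2})$. So the integral of a product of $\phi_j$'s and $\bar\phi_j$'s is $O(\langle\pi/\sqrt N\rangle^{-\infty})$. Hence each Taylor term of $\int G(u)$ satisfies $|\cdot|_l\le C_lN^C$, with $C$ independent of $l$.

In degrees $3,\dots,K$, remove by Lie transforms all monomials which have at most two normal factors and a non-trivial divisor. Every polynomial produced obeys bounds of the same form. The flows exist on a ball of radius $N^{-C}$, and Taylor's formula bounds the remainder.

A surviving monomial with at most two normal factors belongs to $Z$ or to a $B_a$, unless it contains an unmatched factor $z_{n_i}\bar z_{-n_i}$ or its conjugate. In that case $|\pi|\ge N^{2/3}$, so its coefficient is negligible. We put these monomials, and the last term of (3.3), into $R$. ∎

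### 3.4 The leading terms

Let $p$ be the least even $l$ with $c_l\ne0$, and $p'$ the least odd one. Either may be infinite. Define $q\ge1$ by
$$2q+1=\min(p',2p-1).$$
We speak of the *odd case* if $p'<2p-1$, and of the *even case* otherwise.

Trivial divisors occur only in even degree, so $Z$ and the $B_a$ start in degree $2q+2$ of $H\circ\Psi$. For $I_i=2\lambda_{n_i}\varepsilon^2\xi_i$ we have
$$Z=\varepsilon^{2q+2}\mathcal W(\xi)+\cdots,\qquad B_a=\varepsilon^{2q}B^1_a(\xi)+\cdots,$$
with $\mathcal W$ and $B_a^1$ homogeneous of degrees $q+1$ and $q$. We shall need these polynomials only at the coordinate vectors $e_i$. Put
$$T_{ij}=\partial_j\mathcal W(e_i),\qquad F(a,n_i)=2\Lambda_a^{1/2}B_a^1(e_i)\Lambda_a^{1/2},\qquad\Lambda_a=\mathrm{diag}(\lambda_j)\text{ on }\zeta_a .$$

In the odd case only $\int G_{2q+2}(u)$ contributes. In the even case we must add the terms created by removing $\int G_{p+1}(u)$. Expand $g_p(u)=\sum\gamma_X(x)X$ in monomials $X$, with divisors $\varpi_X$, and put $R(\varpi)=(A'-\varpi^2)^{-1}$. Contracting the variables of index $j$ in a Poisson bracket gives the factor
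$$\frac1{2\lambda_j}\Big(\frac1{\lambda_j-\varpi}+\frac1{\lambda_j+\varpi}\Big)=\frac1{\lambda_j^2-\varpi^2}.$$
So the added terms with $\varpi_X+\varpi_{X'}=0$ are $-\frac12\sum XX'\int\gamma_{X'}R(\varpi_X)\gamma_X$.

Leaving the monomials with three normal factors in place does not alter this. Their bracket with the generating function enters with weight $1$ instead of $\frac12$. The excess equals the missing term, because the two divisors are opposite.

Let $U_1=\phi_{n_i}e^{-\mathrm i\theta}+\text{c.c.}$, and let $[\cdot]_\ell$ denote the coefficient of $e^{-\mathrm i\ell\theta}$. Put
$$U_2=-\sum_\ell e^{-\mathrm i\ell\theta}R(\ell\lambda_{n_i})[g_p(U_1)]_\ell,\qquad h_\ell=[g_p'(U_1)]_\ell,\qquad W^{(i)}=[g_{2q+1}'(U_1)+g_p''(U_1)U_2]_0 .$$
Collecting the terms quadratic in the modes $|j|=|j'|=a$, we find that $F(a,n_i)$ has the entries
$$F_{jj'}=\langle W^{(i)}\phi_j,\phi_{j'}\rangle-\sum_{\ell\text{ odd}}\langle R(\lambda_j+\ell\lambda_{n_i})h_\ell\phi_j,h_\ell\phi_{j'}\rangle .\tag{3.5}$$
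For $i\ne l$, the number $T_{il}$ is (3.5) with $j=j'=n_l$. Moreover
$$T_{ii}=(q+1)\int[G_{2q+2}(U_1)+\tfrac12g_p(U_1)U_2]_0 .$$
In the odd case all terms involving $g_p$ are omitted.

Formula (3.5) is exact if $\lambda_j=\lambda_{j'}$. If $|\lambda_j-\lambda_{j'}|\le2N^{-12}$, it holds up to $O(N^{-4})$, since all divisors involved exceed $N^{-4}$. No other entries will be needed, so from now on $F$ is the matrix given by (3.5).

### 3.5 Proof of Theorem 2

Section 6 provides exponents $c_1,\tau$ depending only on $d,q$. Take $L=4q$, $\gamma=\varepsilon^{c_1}$ and $K>4\max(c_1C_0,\,2q+2)$. Let $\mathcal S$ be the set of $n$ satisfying the hypotheses of Proposition 3.1 and the conclusion of Proposition 6.1 below. It has density one.

Put $s=\varepsilon^{K/3}$ and
$$z_{n_i}=(2\lambda_{n_i}\varepsilon^2\xi_i+s^2y_i)^{1/2}e^{-\mathrm i\theta_i}.$$
Replace $\zeta$ by $s\zeta$ and divide $H\circ\Psi$ by $s^2$. We obtain $\mathcal N+\mathcal P$, where $\omega_j=\lambda_{n_j}+\partial_jZ$ and $\Omega_a=\Lambda_a+B_a$ are evaluated at $y=0$.

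The remaining parts of $Z$ and $B_a$, together with $Q$, contribute $O(N^Cs)$ to $|\mathcal P|_{1,1}$. The term $R$ contributes $s^{-2}O(N^C\varepsilon^K+N^{-\infty})$. For $M_0$ and $N_0$ large, therefore, $|\mathcal P|_{1,1}\le\varepsilon^{K/4}$, and Theorem 1 applies. It gives, in $C^L$,
$$\omega_{*j}=\lambda_{n_j}+\varepsilon^{2q}\Big(\frac{\partial_j\mathcal W}{2\lambda_{n_j}}+O(\varepsilon)\Big),\qquad\Omega_{*a}=\Lambda_a+\varepsilon^{2q}\big(B_a^1+O(\varepsilon/\langle a\rangle)\big).\tag{3.6}$$
In Section 6.3 we deduce from (3.6) that $\mathrm{meas}(\mathcal O\setminus\mathcal O_*)\le\varepsilon$.

The bound on $U$ follows from those on $\Psi$ and $\Phi$. Finally $U$ is analytic in $\theta$ and satisfies $U_{xx}=(\omega\cdot\partial_\theta)^2U+VU-f(U)$. By induction it is smooth in $x$. ∎

## 4. KAM step

We follow the scheme of [P1]. Let $|\mathcal P|_{r,s}\le\mu$, and let the derivatives of $\omega$ and $\Omega_a$ be bounded by $2$. Given $\delta>0$, put
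$$\eta=\mu^{1/3},\qquad k_*=2\delta^{-1}|\log\mu|,\qquad\Gamma=C(k_*/\gamma\delta)^C .$$
The constant $C$ depends on $d,L,\tau$ and may be enlarged finitely often. We assume $\Gamma\mu^{1/12}\le1$.

### 4.1 The linearized equation

Let $R$ consist of the terms of $\mathcal P$ of degree at most two with $|k|\le k_*$. Cauchy estimates give
$$|R|_{r-\delta,s/2}\le\Gamma\mu,\qquad|\mathcal P-R|_{r-\delta,2\eta s}\le C\eta\mu+\Gamma\eta^{-2}\mu^2 .\tag{4.1}$$
Let $[R]$ be the part of $R$ whose operators (2.2) are not proper. Up to a constant it is a normal form, with $|\hat\omega|_{C^L}+\langle a\rangle\|\hat\Omega_a\|_{C^L}\le C\mu$.

Let $\chi$ be smooth, equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. Put $\kappa=\frac12\gamma\langle k\rangle^{-\tau}$. Define $F$ by applying
$$\mathrm i\,\chi(\kappa^2\,\mathrm{tr}\,\mathcal L^{-2})\,\mathcal L^{-1}$$
to each block of coefficients of $R-[R]$. We read this matrix as zero where $\mathcal L$ is singular. Its $C^L$ norm is at most $\Gamma$. By Section 2.1, $F$ is real and $|F|_{r-\delta,s/2}\le\Gamma\mu$ on all of $\mathcal O$.

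Call $\xi$ *good* if $\|\mathcal L^{-1}\|\le1/\kappa$ for all proper $\mathcal L$ with $|k|\le k_*$. For good $\xi$ all cut-offs equal $1$, so $\{\mathcal N,F\}+R=[R]$.

### 4.2 The new Hamiltonian

For all $\xi\in\mathcal O$ define $\mathcal N_+=\mathcal N+[R]$ and
$$\mathcal P_+=(\mathcal P-R)\circ X_F^1+\int_0^1\{(1-t)[R]+tR,F\}\circ X_F^t\,dt .$$
For good $\xi$, Taylor's formula gives $(\mathcal N+\mathcal P)\circ X_F^1=\mathcal N_++\mathcal P_+$.

By (2.1), $|F|_{r-\delta,2\eta s}\le\Gamma\mu^{1/3}\ll\delta$. Hence the Lie series converge on $D(r-3\delta,\eta s)$ and at most double the norms. With (2.1) and (4.1),
$$|\mathcal P_+|_{r-3\delta,\eta s}\le C\eta\mu+\Gamma\eta^{-2}\mu^2\le\mu^{5/4}.$$

## 5. Iteration and Convergence

Start from $r_0=s_0=1$, and put
$$\mu_j=\mu^{(5/4)^j},\qquad\delta_j=2^{-j-4},\qquad r_{j+1}=r_j-3\delta_j,\qquad s_{j+1}=\mu_j^{1/3}s_j .$$
If $\mu\le c_0\gamma^{C_0}$ with suitable $c_0,C_0$, then $\Gamma_j\mu_j^{1/12}\le1$ for all $j$. So the step can be repeated indefinitely on $\mathcal O$. The normal forms converge to some $\mathcal N_*$ with the stated bounds.

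Let $\xi\in\mathcal O_*$. For $|k|\le k_{*j}$, the operators of $\mathcal N_j$ and $\mathcal N_*$ differ by at most $C\langle k\rangle\mu_j\le\kappa$. Hence $\xi$ is good at every step.

Each $F_j$ has degree at most two, so its norm does not grow by more than a constant factor when $s$ is increased to $1$. Thus $|F_j|_{r_j-\delta_j,1}\le\mu_j^{3/4}$. The maps $X_{F_0}^1\circ\cdots\circ X_{F_j}^1$ therefore converge uniformly on $D(\frac12,\frac12)$ to a symplectic map $\Phi$.

For the same reason, the vector field of the part of $\mathcal P_j$ of degree at most two is $O(\mu_j)$ on that fixed domain. Passing to the limit proves Theorem 1. ∎

## 6. Measure Estimates

By (3.6), every operator (2.2) of $\mathcal N_*$ has the form
$$\mathcal L=D_0+\varepsilon^{2q}\big(D_1(\xi)+O(\varepsilon\langle k\rangle)\big).\tag{6.1}$$
The matrix $D_0$ is diagonal, with entries (3.4). The matrix $D_1$ is a homogeneous polynomial of degree $q$ and size $O(N^C\langle k\rangle)$. We must show that $D_0$ and $D_1$ do not degenerate together.

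### 6.1 The frequency shifts

Put $w(x)=x+1/x$. In the even case let $\mathcal R$ be the finite set of $\rho>0$ such that $\rho$ or $w(\rho)$ is an odd integer at most $p-1$. Let
$$E(x)=\frac2m\sum_{\substack{1\le\ell\le p-1\\ \ell\text{ odd}}}\frac{b_\ell^2}{\ell^2-w(x)^2},\qquad b_\ell=pc_p\binom{p-1}{(p-1+\ell)/2}\ne0 .$$
The non-real poles of $E$ are the four points of the unit circle where $w=\pm1$. In the odd case put $\mathcal R=\emptyset$ and $E=0$.

We require $\mathrm{dist}(\rho n_i,\mathbb Z)\ge\delta$ for the irrational $\rho\in\mathcal R$. For generic $\nu$, the sets $\nu_i\mathcal R$ are pairwise disjoint.

**Lemma 6.1.** *There are constants $P,S$ and a smooth function $W$ of mean $P$ such that, along typical sequences, $F=F(a,n_i)$ and $T$ behave as follows.*

*(a) If $a$ is constant, the compression of $F$ to an eigenspace of $A$ has an asymptotic expansion in the powers $n_i,1,n_i^{-1},\dots$.*

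*(b) If $a\to\infty$ and $a/N\to0$, then $F=W_a+O(a/N)$. Here $W_a=P+O(a^{-2})$ is the compression of $W$ to $E_a$.*

*(c) If $a/N$ is bounded below, then $F=O(N^2)$. If also $\mathrm{dist}(a,n_i\mathcal R)\to\infty$, then $F=O(1+N/\mathrm{dist}(a,n_i\mathcal R))$.*

*(d) If $a\asymp N$, then $F_{-a,-a}=P+o(1)$ and the off-diagonal entries are $o(1)$. If also $a/n_i$ stays away from $\mathcal R$, then $F_{aa}=P+E(a/n_i)+o(1)$.*

*(e) $T=T^0(\nu)+N^{-1}T^1(\nu)+N^{-2}T^2(\nu)+O(N^{-3})$, with rational $T^l$, and*
$$T^0_{ii}=S,\qquad T^0_{ij}=P+E(\nu_i/\nu_j)\quad(i\ne j).$$

*In the odd case $W=P\ne0$, $S=P/(q+1)$, $T=T^0+O(N^{-2})$, and $F=P+O(N^{-2})$ for all $a$.*

The matrix $T^0$ is symmetric. With $\mathbf 1=(1,\dots,1)$, define the rational functions
$$\alpha=(T^0)^{-1}\mathbf 1,\qquad\beta=(T^0)^{-1}(\nu_1^2,\dots,\nu_d^2),\qquad\Delta=1-P\,\mathbf 1\cdot\alpha .$$

**Lemma 6.2.** *We have $\det T^0\not\equiv0$ and $\Delta\not\equiv0$, and the $\beta_i$ are linearly independent over $\mathbb R$. In the even case the $\nu_i\beta_i$ are also linearly independent over $\mathbb R$, and none of*
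$$\alpha_i,\qquad\alpha_i\beta_j-\alpha_j\beta_i\ \ (i\ne j),\qquad\Delta\beta_i+P\alpha_i\,\mathbf 1\cdot\beta$$
*vanishes identically.*

Both lemmata are proved in the Appendix. We also need the following consequence of Weyl's criterion and van der Corput's third derivative test [T, Theorem 5.11].

**Lemma 6.3.** *Let $Y\le|\psi'''|\le CY$ on a fixed interval $J$, where $\psi$ and $Y$ may depend on $N$. If $Y\to\infty$ and $Y/N^3\to0$, the numbers $\psi(l/N)$, $l\in\mathbb Z\cap NJ$, become equidistributed modulo $1$.*

Indeed, each normalized Weyl sum is $O((Y/N^3)^{1/6}+Y^{-1/6})$.

### 6.2 Transversality

**Proposition 6.1.** *For $n$ in a set of density one, $\|T^{-1}\|\le N$ and the following holds. Let $\mathcal L$ be proper and $0<\eta\le N^{-12}$. Suppose that the spectral projection $\Pi$ of $D_0$ on $[-\eta,\eta]$ is non-zero, and that $D_0$ has no eigenvalue with modulus in $(\eta,3\eta]$. Then, for some $i$, all eigenvalues of $\Pi D_1(e_i)\Pi$ on the range of $\Pi$ have modulus at least $N^{-2}$.*

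*Proof.* The bound on $T^{-1}$ follows from Lemmata 6.1(e) and 6.2. Suppose that the second assertion fails along a typical sequence. We pass to subsequences freely, and evaluate $\alpha,\beta,\Delta$ at the limit of $\nu$.

Put $t_j=k_j/\lambda_{n_j}$. For each $i$ choose an eigenvector of $\Pi D_1(e_i)\Pi$ with a small eigenvalue. We get
$$Tt=-h+O(N^{-2}),\qquad h=h^a+h^b,\tag{6.2}$$
$$\sum_jk_j\lambda_{n_j}+\iota\lambda+\iota'\lambda'=O(N^{-12}).\tag{6.3}$$
Here $\lambda,\lambda'$ are frequencies of the clusters $a,b$. The number $h_i^a$ lies in the numerical range of $\iota\Lambda_a^{-1/2}F(a,n_i)\Lambda_a^{-1/2}$, and similarly for $h_i^b$. A cluster is absent if its sign is $0$.

**Step 0: bounded $k$.** If $k$ is bounded, the divisor (6.3) is trivial by Lemma 3.1. Since $\mathcal L$ is proper, its normal factors are then one or two of the variables $z_{-n_j}$ or their conjugates.

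By Lemma 6.1(d) and (e), the vector $(2ND_1(e_i))_i$ tends to $\pm v_j$, $\pm2v_j$ or $\pm v_j\pm v_l$ with $j\neq l$, where
$$v_j=(P\mathbf 1-T^0e_j)/\nu_j .$$
None of these vanishes identically. In the odd case $v_j$ is a non-zero multiple of $e_j$. In the even case $v_j$ has poles, and so does the $j$-th entry of $v_j\pm v_l$. This is a contradiction for generic $\nu$.

So $|k|\to\infty$. *It now suffices to show that $h=O(1/N)$*, since then (6.2) makes $k$ bounded.

**Classification of the clusters.** By Lemma 6.1, each cluster present is of one of four types.

- *Far*: $a/N\to\infty$. Then $h^a=o(1/N)$.
- *Middle*: $a\asymp N$. Then $h^a=\chi e_i+O(1/N)$ for some $i$, with $\chi=O(N)$. Moreover $\chi\to0$ unless $a=\lfloor\rho n_i\rfloor+\mathrm{const}$ for some $\rho\in\mathcal R$. In that event we say that $a$ is *attached* to $i$. In the odd case $\chi=0$.
- *Low*: $a\to\infty$ and $a/N\to0$. Then $h^a=\iota Pa^{-1}\mathbf 1+O(a^{-3}+1/N)$.
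- *Constant*.

Constant and attached clusters are called *rigid*. For a rigid cluster we may take $h_i^a$ to be an eigenvalue of the compression of $\iota F(a,n_i)/\lambda$ to an eigenspace of $A'$. To see this, note that the gap of the cluster is either zero or a fixed positive number. If it is zero, $\Pi$ acts as the identity on that tensor factor. If it is positive, either $\Pi$ sees only one level of $a$, or both clusters are constant and split and the compression is diagonal.

Apply Rellich's theorem to a truncation of the expansion in Lemma 6.1(a). For a constant cluster, $h_i^a$ is then one of finitely many functions
$$d_1n_i+d_0+d_{-1}/n_i+O(N^{-2}).\tag{6.4}$$

If no cluster is far, (6.3) gives $\sum t_j\lambda_{n_j}^2=O(N)$. By (6.2) this means
$$\beta\cdot h=O(1/N)+o(|h|).\tag{6.5}$$
If all clusters present are far, then $h=o(1/N)$ and we are done.

**Step 1: all clusters are rigid or far, odd case.** The rigid clusters are constant, and $h=\chi\mathbf 1+o(1/N)$ with $\chi$ constant. If no cluster is far, (6.5) gives $\chi=0$.

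Otherwise $a$ is constant and $b$ is far. Then (6.2) gives $k_j=t^*n_j+o(1)$, where $t^*\ne0$ belongs to a countable set. If $t^*$ is irrational, this violates a requirement. If it is rational, then $k_j=t^*n_j$, and (6.3) gives $\iota'b=-t^*|n|^2(1+o(1))$, with $|n|$ the Euclidean norm. Reducing (6.3) modulo $1$ and using (3.1),
$$\frac{dmt^*}2+\iota\lambda+\frac1{N^2}\Big(t^*c\sum_j\nu_j^{-2}-\frac m{2t^*|\nu|^2}\Big)\in\mathbb Z+o(N^{-2}).$$
The constant term must be an integer, so the bracket vanishes in the limit. But $m\ne0$, and $|\nu|^2\sum\nu_j^{-2}$ is not constant for $d\ge2$. This is impossible for generic $\nu$.

**Step 2: all clusters are rigid or far, even case.** There are countably many choices of signs and of rigid clusters, an attached cluster being specified by $\rho$, $i$ and the offset. Fix one choice. Let $k(n)$ be any of the finitely many real vectors obtained from (6.2) by dropping the error and the far cluster. Then $k=k(n)+o(1)$. We claim that
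$$|k(n)|\le Y_0\quad\text{or}\quad\mathrm{dist}(k(n),\mathbb Z^d)\ge\delta\tag{6.6}$$
fails only on a set whose upper density tends to $0$ as $Y_0\to\infty$ and $\delta\to0$. Thus (6.6) can be included among our requirements, and it contradicts $k\in\mathbb Z^d$, $|k|\to\infty$.

To prove the claim, let $N$ denote a fixed large scale. Let $\nu=n/N$ range over a small cube on which the finitely many functions $\Phi$ involved here do not vanish. Changing the scale alters $A'$ only negligibly.

Suppose first that no cluster is attached to some index $j$. Fix $n_i$ for $i\ne j$, and vary $n_j$. The clusters then stay fixed. So the $h_i$, $i\ne j$, are constants of size $O(N)$. By (6.4) and Lemma 6.1(d),
$$h_j=Nd_1\nu_j+d_0+N^{-1}h^1(\nu_j)+o(1/N),$$
with $h^1$ bounded in $C^3$. Let $h^0$ be the vector with entries $h_i$ for $i\neq j$, and $Nd_1\nu_j+d_0$ in place $j$. Let $Y/N$ be the largest modulus of the $h_i$, $Nd_1$ and $d_0$. Then $Y\le CN^2$, and $Y\ge Y_0/C$ if $|k(n)|>Y_0$. By Lemma 6.1(e),
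$$k(n)=Y\kappa(\nu_j)+\psi(\nu_j)+o(1),\qquad\kappa=-\mathrm{diag}(\nu)\,(T^0)^{-1}\frac{Nh^0}Y,\qquad\|\psi\|_{C^3}\le C\Big(1+\frac YN\Big).$$

The functions $\kappa$ form a compact family of rational functions of $\nu_j$. We show that none has $\kappa'''\equiv0$. Otherwise the entries of $\kappa$ are polynomials of degree at most two. Put $\tilde t_l=\kappa_l/\nu_l$, so that $T^0\tilde t=-Nh^0/Y$.

- In a row $i\ne j$, the entry $T^0_{ij}$ has four non-real poles on the circle $|\nu_j|=\nu_i$, and all other terms are regular there. So $\kappa_j$ has four zeros, and $\kappa_j\equiv0$.
- In row $j$ these circles are distinct for different $i$. The same argument gives $\kappa_i\equiv0$ for all $i$.

This contradicts $h^0\ne0$.

Now take any sequence of such lines with $N,Y\to\infty$ and $\kappa$ convergent. Some entry of the limit has non-zero third derivative except at finitely many points. Away from these points Lemma 6.3 applies. So that entry of $k(n)$ becomes equidistributed modulo $1$, and the claim follows.

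One case remains: $d=2$, with $a$ attached to $1$ and $b$ attached to $2$. Here we vary $n_2$, and define $k(n)$ by the first row of (6.2) and by (6.3) divided by $N^2$. By Lemma 6.1(d), the right-hand side is $(\mathrm{const},0)+N^{-1}h^1(\nu_2)+o(1/N)$. The leading matrix has rows $(S,T^0_{12})$ and $(\nu_1^2,\nu_2^2)$, and determinant $\beta_2\det T^0\not\equiv0$. If $\kappa'''\equiv0$, the first row gives $\kappa_2\equiv0$ and the second gives $\kappa_1\equiv0$. We conclude as before.

**Step 3: some cluster $b$ is neither rigid nor far.** Then $h^b\to0$. We first show that $h\to0$. This is clear unless $a$ is rigid, and then (6.5) holds.

- If $a$ is attached to $i$, then (6.5) and $\beta_i\ne0$ give $h^a\to0$.
- If $a$ is constant, the linear independence of the $\nu_i\beta_i$, and then of the $\beta_i$, shows that $d_1=d_0=0$ in (6.4) for every $i$. So $h^a=O(1/N)$. (In the odd case $d_1=0$ from the start.)

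Hence $h\to0$ and $t\to0$.

Suppose that $a=b$ is low and $\iota=-\iota'$. The eigenvalues of $D_0$ are $D,D,D\pm g$, where $g$ is the gap of the cluster. If two different ones lie in $[-\eta,\eta]$, then all lie in $[-3\eta,3\eta]$. So $\Pi$ is the identity or projects onto a single level. By Lemma 6.1(b), in both cases
$$h=\chi v+O(1/N)\qquad\text{with }v\in\{0,\pm1\}^d .$$
If $v\ne0$, then $\beta\cdot v\ne0$. So (6.5) gives $h=O(1/N)$.

In all other cases let $\chi_0$ be the sum of $\iota/a$ over the low clusters. Their errors $O(a^{-3})$ are $o(|\chi_0|)$, because $|1/a-1/b|\ge1/(2a^2)$ for $a<b$. Let $\chi_i$ be the sum of the coefficients $\chi$ of the middle clusters in direction $e_i$. Then
$$h=P\chi_0\mathbf 1+\sum_i\chi_ie_i+\mathrm{err},\qquad\mathrm{err}=O(1/N)+o\Big(|\chi_0|+\sum|\chi_i|\Big).$$

Reduce (6.3) modulo $1$. Since $t\to0$, a constant cluster must have an integer frequency. By (3.1), the remaining terms give $\mathbf 1\cdot t+\chi_0=\mathrm{err}$. By (6.2) this is
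$$\Delta\chi_0-\sum_i\alpha_i\chi_i=\mathrm{err}.\tag{6.7}$$

At most two of the unknowns $\chi_0,\chi_i$ are present. If there is only one, it is $O(1/N)$ by (6.7), because $\Delta$ and $\alpha_i$ are non-zero. If there are two, no cluster is far, and (6.5) supplies
$$P(\mathbf 1\cdot\beta)\chi_0+\sum_i\beta_i\chi_i=\mathrm{err}.$$
The determinant of the resulting $2\times2$ system is $\pm(\alpha_i\beta_j-\alpha_j\beta_i)$ or $\Delta\beta_i+P\alpha_i\,\mathbf 1\cdot\beta$. It is non-zero by Lemma 6.2. In every case $h=O(1/N)$. ∎

### 6.3 The excluded set

**Lemma 6.4.** *Let $\mathcal L$ be a proper operator of $\mathcal N_*$, or a scalar $k\cdot\omega_*+l$ with $k\ne0$ and $l\in\mathbb Z$. For $M_0$ large and all $\kappa>0$,*
$$\mathrm{meas}\{\xi:\|\mathcal L^{-1}\|>1/\kappa\}\le(\kappa\varepsilon^{-2q-1})^{1/4q}.$$

*Proof.* We may assume $\kappa\le\varepsilon^{2q+1}$. Divide (6.1) by $\varepsilon^{2q}\langle k\rangle$, obtaining $\hat D_0+\hat D_1+O(\varepsilon)$.

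The matrix $\hat D_0$ has at most four eigenvalues. So for one of the five numbers $\Theta=\varepsilon^{-5^j/10^4}$, $0\le j\le4$, none has modulus in $(\Theta,\Theta^5]$. We have $\Theta\le\varepsilon^{-1/16}$. For $M_0$ large, all factors $N^C$ below are at most $\Theta^{1/10}$.

Let $\Pi$ be the spectral projection of $\hat D_0$ on $[-\Theta,\Theta]$, and let $u$ be its rank. If $u=0$, the set in question is empty. Otherwise,
$$|\det\Pi\hat D_1(e_i)\Pi|\ge N^{-C}\qquad\text{for some }i.$$
For $|k|\le N^C$ this is Proposition 6.1. For larger $k$, and for the scalars, it follows from $\max_i|(Tt)_i|\ge c|k|/N^2$.

The block complementary to $\Pi$ has inverse $O(\Theta^{-5})$. Hence, in $C^{4q}$, the Schur complement $\Sigma$ satisfies
$$\Sigma=\Pi(\hat D_0+\hat D_1)\Pi+O(\Theta^{-4}),\qquad\det\Sigma=\det\Pi(\hat D_0+\hat D_1)\Pi+O(\Theta^{-1}).$$
The last determinant is a polynomial of degree $qu$, in which $\xi_i^{qu}$ has coefficient $\det\Pi\hat D_1(e_i)\Pi$. So $|\partial_{\xi_i}^{qu}\det\Sigma|\ge N^{-C}$ on all of $\mathcal O$.

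If $\|\mathcal L^{-1}\|>1/\kappa$, Cramer's rule gives $|\det\Sigma|\le C\Theta^4\kappa\varepsilon^{-2q}$. On an interval where $|\psi^{(l)}|\ge c$, the set $\{|\psi|<\delta\}$ has measure at most $C_l(\delta/c)^{1/l}$ (see [CY, Appendix]). Applying this in the variable $\xi_i$ proves the lemma. ∎

We now sum these estimates. By (3.6), $\Omega_{*a}=a+O(1/\langle a\rangle)$ and $|\omega_*|\le CN$. So only operators with $|\iota a+\iota'b|\le CN\langle k\rangle$ can have $\|\mathcal L^{-1}\|>1$.

Define $\kappa_1$ by $(\kappa_1\varepsilon^{-2q-1})^{1/4q}=\varepsilon^2\langle k\rangle^{-d-2}$. Exclude the $\xi$ for which $|k\cdot\omega_*+l|<\kappa_1$ for some $k\ne0$ and $l\in\mathbb Z$. By Lemma 6.4 this costs measure $O(N\varepsilon^2)$. For the remaining $\xi$, every proper operator with $\iota=-\iota'\neq0$ and $\min(a,b)\ge C/\kappa_1$ has $\|\mathcal L^{-1}\|\le2/\kappa_1$.

For each $k$ there remain $O(N^2\langle k\rangle^2\kappa_1^{-2})$ operators. Apply Lemma 6.4 to them with $\kappa$ defined by
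$$(\kappa\varepsilon^{-2q-1})^{1/4q}=\varepsilon^2\kappa_1^2\langle k\rangle^{-d-3}.$$
Then $\kappa=\varepsilon^{c_1}\langle k\rangle^{-\tau}\le\kappa_1/2$, with $c_1,\tau$ depending only on $d,q$. The total excluded measure is $O(N^2\varepsilon^2)\le\varepsilon$. This completes the proof of Theorem 2.

## 7. Appendix

**Proof of Lemma 3.1.** Suppose that a non-trivial divisor is smaller than $N^{-4}$ along a typical sequence. Put $X=\iota|j|$ and $X'=\iota'|j'|$, and extend $\vartheta$ as an odd function. For generic $\nu$ and $k\ne0$, both $k\cdot\nu$ and $\sum k_i/\nu_i$ are non-zero. Their product is a constant function only if $k=k_ie_i$, and it then equals $k_i^2$.

*Both $X$ and $X'$ are bounded.* Then $k=0$. The divisor is a non-zero constant along a subsequence, which is a contradiction.

*Only $X$ is bounded.* Then $k\ne0$, the constant $l=\iota\lambda_j$ is an integer, and $X'=-k\cdot n-l$. Moreover
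$$\sum k_i\vartheta(n_i)-\vartheta(k\cdot n+l)=O(N^{-4}).$$
The leading order gives $(k\cdot\nu)\sum k_i/\nu_i=1$, so $k=\pm e_i$. The left side is then $\asymp|l|N^{-2}$. Hence $l=0$, so $\iota=0$ and the divisor is trivial.

*Both are unbounded.* Then $k\cdot n+X+X'=0$, and $k=0$ gives a trivial divisor. For $k\ne0$, the vanishing of the fractional part forces $|X|,|X'|\asymp N$ and
$$1/X+1/X'=-\sum k_i/n_i+O(N^{-3}).$$
So $X/N$ and $X'/N$ approach the roots $x(\nu),x'(\nu)$ of
$$x^2+(k\cdot\nu)\,x+\frac{k\cdot\nu}{\sum k_i/\nu_i}=0 .$$

The discriminant vanishes identically only for $k=\pm2e_i$. In that case $|X|,|X'|=n_i\pm l$ with $l=o(N)$. By (3.1), the divisor is $\asymp l^2N^{-3}$ if $l\ne0$. So $l=0$ and it is trivial.

For other $k$ the roots are simple, and $X=x(n)+O(1/N)$. Suppose that $x$ is not a linear form with rational coefficients. Then $\mathrm{dist}(x(n),\mathbb Z)\ge\delta$ is an admissible requirement, and we have a contradiction. For linear $x$, admissibility is Weyl's theorem. A non-linear $x$ is homogeneous of degree one, so it is not a polynomial and some $\partial_i^3x\not\equiv0$. Lemma 6.3 then applies with $Y\asymp N$.

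Finally let $x$, and hence $x'$, be rational linear forms. We have $x+x'=-k\cdot\nu$ and $1/x+1/x'=-\sum k_i/\nu_i$.

- If they are not proportional, comparing poles gives $x=\pm\nu_i$ and $x'=\pm\nu_l$. The divisor is then trivial.
- If they are proportional, then $k=k_ie_i$, and $x/\nu_i$ is a rational root of $Z^2+k_iZ+1$. Such a root is $\pm1$ and is double, a case already treated. ∎

**Proof of Lemma 6.1.** In the odd case $W^{(i)}=P|\phi_{n_i}|^{2q}$ with $P=(2q+1)\binom{2q}qc_{2q+1}$. Also $T_{ii}=\frac P{q+1}\int|\phi_{n_i}|^{2q+2}$. All assertions then follow from (3.2).

In the even case write $n$ for $n_i$. Let $|J|\asymp N$, and let $s$ be bounded in $C^\infty$. By (3.2), the coefficients of $e^{\mathrm iJx}s$ in the basis $\phi_j$ decay rapidly away from $j=J$. By Lemma 3.1, the resolvents in Section 3.4 are $O(N^4)$. So, up to negligible terms,
$$R(\varpi)\,e^{\mathrm iJx}s=e^{\mathrm iJx}\sum_{|l|\le\sqrt N}\frac{\langle s,e^{\mathrm ilx}p_{J+l}\rangle}{\lambda_{J+l}^2-\varpi^2}\,e^{\mathrm ilx}p_{J+l},\tag{7.1}$$
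where $p_{-a}=\bar p_a$. The numerators decay rapidly in $l$. By (3.1) and (3.2), the right side has a complete expansion whenever $s$ has one and the leading terms of the denominators do not vanish.

*The multiplier $W^{(i)}$.* The harmonic $[g_p(U_1)]_\ell$, $\ell$ even, is $e^{\mathrm i\ell nx}(\mathrm{const}+O(1/N))$. For $\ell\ne0$ take $J=\ell n$ and $\varpi=\ell\lambda_n$. The denominators in (7.1) are $m(1-\ell^2)+O(N^{-2})$ for $l=0$, and $\asymp N|l|$ otherwise. For $\ell=0$ the resolvent is $A'^{-1}$.

Hence $W^{(i)}$ and $T_{ii}$ have complete expansions in $1/n$. Their leading terms are $W=\mathrm{const}+\mathrm{const}\cdot A^{-1}1$ and a constant $S$. We put $P=\int W$, and (3.2) gives $W_a=P+O(a^{-2})$.

It remains to study the sum in (3.5). There $h_\ell=e^{\mathrm i\ell nx}(b_{|\ell|}+O(1/N))$ and $\varpi=\lambda_j+\ell\lambda_n$.

(a) Use (7.1) with $J=\ell n$. For $l\ne\lambda_j$ the denominator has leading term $2\ell n(l-\lambda_j)$. For $l=\lambda_j$ the leading term is $m(1-\ell^2)$ if $|\ell|\ge3$, and $-\ell ml/n$ if $|\ell|=1$. So the expansion has order at most $n$.

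(b) We have $|\varpi|\asymp N$, and $\varpi$ is at distance $\asymp1/a$ from the integers. The frequencies of size $N$ are within $O(1/N)$ of integers. So $\|R(\varpi)\|=O(a/N)$.

(c) Now $\varpi=J+O(1/N)$ with $J=a+\ell n$. If $|J|\to\infty$, only the cluster $|J|$ can be close to $|\varpi|$. By (3.1), with $w=w(a/n)$,
$$\lambda_J^2-\varpi^2=-m\ell(\ell+w)+O(J^{-2}+wN^{-2}).\tag{7.2}$$
The factor $\ell+w$ is small only when $a$ is near $\rho n$ for an irrational $\rho\in\mathcal R$. There $|J|\asymp N$ and $|\ell+w|\asymp|a-\rho n|/N\ge\delta/N$. This gives both bounds for $\|R(\varpi)\|$.

If $J$ is constant, $R(\varpi)$ is bounded unless $J^2$ is an eigenvalue of $A$. In that case $J\ne0$, and $|\varpi-J|=|\vartheta(a)+\ell\vartheta(n)|\ge cN^{-2}$. So $\|R(\varpi)\|=O(N^2)$.

(d), (e) The off-diagonal entries have momentum $2a$ and are negligible. For $j=-a$, the function $h_\ell\phi_j$ is concentrated near the wave number $\ell n-a$. Its modulus differs from $|\varpi|$ by at least $cN$, so these terms are $O(N^{-2})$.

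For $j=a$ with $a/n$ away from $\mathcal R$, formulas (7.1) and (7.2) give a complete expansion. Its leading term is
$$P+\sum_{\ell\text{ odd}}\frac{b_{|\ell|}^2}{m\ell(\ell+w)} .$$
Pairing $\ell$ with $-\ell$ turns the sum into $E(a/n)$. ∎

**Proof of Lemma 6.2.** In the odd case $T^0=P(\mathbf 1\mathbf 1^t-\frac q{q+1}\mathrm{Id})$. This is a constant invertible matrix, and $\Delta=1-d/(d-\frac q{q+1})\ne0$.

In the even case it suffices to test the assertions at complex $\nu$. Split the indices into pairs and, if $d$ is odd, one triple. Within a group put
$$\nu_l=\varrho\,e^{2\pi\mathrm il/3}e^{\eta y_l},$$
where the moduli $\varrho>0$ of the groups are generic. As $\eta\to0$, we have $w\to-1$ inside the groups. So $\eta T^0$ tends to a block diagonal matrix $\mathsf M$ with zero diagonal.

Up to a common non-zero factor, the off-diagonal entries of $\mathsf M$ are as follows. In a pair they equal $1/\delta$, where $\delta=y_2-y_1$. In the triple, the entry not involving the index $l$ is $1/\delta_l$, where the $\delta_l$ are the cyclic differences of the $y$'s. These parameters are free, apart from $\delta_1+\delta_2+\delta_3=0$. One checks that
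$$\mathsf M^{-1}v=\delta\,(v_2,v_1)\quad\text{for a pair},\qquad2(\mathsf M^{-1}v)_1=-\frac{\delta_2\delta_3}{\delta_1}v_1+\delta_3v_2+\delta_2v_3\quad\text{for the triple},$$
and cyclically. Hence $\det T^0\not\equiv0$ and $(T^0)^{-1}=\eta\mathsf M^{-1}+O(\eta^2)$.

It follows that $\Delta\to1$, and that $\alpha_i/\eta$ and $\beta_i/\eta$ have non-zero limits. Thus $\Delta$, $\alpha_i$ and $\Delta\beta_i+P\alpha_i\,\mathbf 1\cdot\beta$ do not vanish identically.

Consider a real linear relation among the $\nu_i^e\beta_i$, with $e=0$ or $1$. The groups have independent parameters, so the relation holds in the limit within each group. In a pair the two terms have the non-real ratio $(\nu_2/\nu_1)^{2-e}$. In the triple only the $l$-th term has a pole at $\delta_l=0$. So the relation is trivial.

Finally, by permutation symmetry it suffices to treat $\alpha_1\beta_2-\alpha_2\beta_1$. Its leading term is a non-zero multiple of $\nu_1^2-\nu_2^2\ne0$. This holds when $1,2$ form a pair, and also in the triple at $(\delta_1,\delta_2,\delta_3)=(1,1,-2)$. ∎
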